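\documentclass[10pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\renewcommand{\setminus}{\smallsetminus}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hD}{\widehat{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\begin{document}

\title{Volume from arbitrary link diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the twist number of any prime, twist-reduced diagram of a
hyperbolic link determines the volume of the link, up to a factor of
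order $\log^2 c$ and an additive error of order $c - \spn V$. Here $c$ is
the number of crossings and $V$ is the Jones polynomial. The diagram need
not be alternating, adequate, or highly twisted. The proof has two halves,
one combinatorial and one geometric. The combinatorial half also bounds the
volume of every hyperbolic link from above in terms of its Jones polynomial,
with the same additive error, and shows that a diagram for which this error
is small has nearly the least possible twist number.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A diagram of a hyperbolic link always gives an upper bound on the volume of
its complement. Lower bounds are much harder to come by, because a
complicated diagram may represent a simple link. The known lower bounds
exclude this possibility by asking the diagram to have a special form.
Lackenby \cite{lack-volume} treated alternating diagrams. Futer and Purcell
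\cite{fp} left the alternating world by requiring many crossings in every
twist region; they obtained hyperbolicity, a genus bound, and the absence of
exceptional surgeries. With Kalfagianni, they went on to bound the volume of
highly twisted links \cite{fkp-filling} and of semi-adequate links
\cite{fkp-guts}.

In this paper, we prove a lower bound on volume that asks for no such form.
The extent to which a diagram can overstate the volume turns out to be
controlled by one classical integer: the amount by which its crossing number
exceeds the span of the Jones polynomial. We begin with the terms needed to
say this precisely.

\subsection{Twist regions and the defect}

All diagrams in this paper are connected and lie on $S^2$. We write $c(D)$
for the number of crossings of a diagram $D$.

\begin{define}\label{reduced-def}
Two crossings of $D$ belong to the same \emph{twist region} if they are
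joined by a chain of bigon faces. The \emph{twist number} $t(D)$ is the number
of twist regions. We call $D$ \emph{reduced} if
\begin{enumerate}
\item $D$ is \emph{prime}: a simple closed curve that meets $D$ transversely
in two points always has a side with no crossings;
\item $D$ is \emph{twist-reduced}: two crossings that have the same pair of
faces at opposite corners always lie in the same twist region; and
\item no bigon of $D$ can be removed by a Reidemeister II move.
\end{enumerate}
\end{define}

These are the usual normalizations of \cite{lack-volume, fp}. They place no
restriction on a hyperbolic link: any of its diagrams can be made reduced, by
flypes and by deleting crossings, with no increase in $c(D)$.

\begin{define}
Let $D$ be a diagram of a link $K \subset S^3$, and let $V_K$ be the Jones
polynomial of $K$. The \emph{defect} of $D$ is
$$d(D) = c(D) - \spn V_K .$$
\end{define}

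Kauffman \cite{kauffman}, Murasugi \cite{murasugi}, and Thistlethwaite
\cite{thistle} showed that $d(D) \geq 0$, with equality for reduced alternating
diagrams. For an adequate diagram, $d(D)$ is the genus of the Turaev surface
\cite{lick-thistle, turaev}. Our main result is the following.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. Let $D$ be any
reduced diagram of a hyperbolic link $K \subset S^3$. Then
$$\vol(S^3 \setminus K) \;\geq\; \frac{t(D) - C\, d(D)}{C \log^2 c(D)} \, .$$
\end{theorem}

In the other direction, Lackenby, Agol, and D.~Thurston \cite{lack-volume}
proved that every diagram of a hyperbolic link satisfies
\begin{equation}\label{upper}
\vol(S^3 \setminus K) \leq 10\, v_3 \,(t(D)-1),
\end{equation}
where $v_3$ is the volume of a regular ideal tetrahedron. So whenever the defect
is a small fraction of the twist number, the diagram determines the volume to
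within a factor of order $\log^2 c(D)$.

\subsection{Crossing changes and Dehn surgery}

The defect can often be found by inspection. One crossing change can turn an
alternating knot into the unknot, but a local condition prevents this kind of
collapse, even when many crossings are changed at once.

\begin{theorem}\label{changes}
Let $D_0$ be a reduced alternating diagram. Let $N$ be a set of $n$ crossings,
each forming a twist region by itself. Suppose that in each of the two Tait
graphs of $D_0$,
\begin{enumerate}
\item endpoints of distinct edges of $N$ are at distance at least $3$, and
\item for each edge of $N$, the number of common neighbors of its two endpoints
is different from $1$.
\end{enumerate}
Let $D$ be the result of changing all the crossings in $N$. Then $d(D) = 3n$.
Hence, if $D$ represents a hyperbolic link $K$, then
$$\vol(S^3 \setminus K) \;\geq\; \frac{t(D) - 3Cn}{C \log^2 c(D)} \, .$$
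\end{theorem}

For example, in a diagram that is mostly a square grid, one may change a fixed
positive proportion of the crossings. The resulting diagram is adequate on
neither side and is far from highly twisted. For $n=1$, the computation of the
defect is due to Dasbach and Lowrance \cite{das-low}.

Futer, Kalfagianni, and Purcell \cite[Theorem 3.4]{fkp-filling} showed that
$p/q$ surgery on a hyperbolic knot, for $\abs{q} \geq 12$, retains at least the
fraction $(1 - 127/q^2)^{3/2}$ of the volume. Thus Theorem \ref{main} passes to
closed manifolds.

\begin{corollary}
If $K$ is a hyperbolic knot, then the lower bound of Theorem \ref{main}, with a
larger universal constant, holds for the volume of every $p/q$ surgery on $K$
with $\abs{q} \geq 12$.
\end{corollary}

We should be clear about what is not proved. Hyperbolicity is a hypothesis
here, and we do not rule out exceptional surgeries as \cite{fp} does. Our
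constants are effective but very large. Finally, the bounds of
\cite{lack-volume, fkp-filling} have no logarithmic factor, so they remain
stronger for the diagrams that they cover. We do not know whether that factor
can be removed in general.

\subsection{Two estimates for the Jones polynomial}

We connect the diagram to the geometry through the average size of $V_K$ on the
unit circle.

\begin{define}
With $\log^+ = \max(\log, 0)$, the \emph{Jones height} of a link $K$ is
$$h(K) = \frac{1}{2\pi} \int_0^{2\pi} \log^+ \abs{V_K(e^{i\theta})} \, d\theta .$$
\end{define}

The heart of the paper is the second inequality of the next theorem.

\begin{theorem}\label{twist-height}
There is a universal constant $C$ such that every reduced diagram $D$ of a link
$K$ with $k$ components satisfies
$$\frac{h(K)}{C} \;\leq\; t(D) \;\leq\; C \bigl( h(K) + d(D) + k \bigr).$$
\end{theorem}

Dasbach and Lin \cite{das-lin} found the twist number of an alternating diagram
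in the second and penultimate coefficients of $V_K$. There are related results for
adequate diagrams by Stoimenow \cite{stoimenow} and by Futer, Kalfagianni, and
Purcell \cite{fkp-filling}. All of these need the extreme terms of the state sum
to survive. In Theorem \ref{twist-height}, those terms may cancel to any depth,
at a cost that is linear in the depth.

One consequence is a coarse form of Tait's first conjecture, with twist regions
in place of crossings. Another extends the upper bound in the ``volumish
theorem'' of \cite{das-lin} to all hyperbolic links.

\begin{corollary}\label{consequences}
There is a universal constant $C$ such that the following hold.
\begin{enumerate}
\item If $D$ is a reduced diagram of a non-trivial link and $D'$ is any other
diagram of that link, then $t(D) \leq C \bigl( t(D') + d(D) \bigr)$.
\item If $K$ is a hyperbolic link with $k$ components and crossing number
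$c(K)$, then
$$\vol(S^3 \setminus K) \leq C \bigl( h(K) + c(K) - \spn V_K + k \bigr).$$
\end{enumerate}
\end{corollary}

The paper is organized as follows. In Section \ref{states}, we rewrite the
Kauffman bracket as a sum over sets of twist regions. In Section \ref{cluster},
we show that at small positive values of the variable, the normalized product of
the Jones polynomials of $K$ and its mirror image is exponentially small in $t(D)$.
The method is a cluster expansion, of the kind that Sokal \cite{sokal} used for
graphs of bounded degree. The new work lies in handling faces with many sides and
the places where $D$ fails to alternate. A polynomial with integer coefficients
cannot be very small on an interval without being large somewhere else, and in
Section \ref{circle} this gives Theorem \ref{twist-height}. In Section
\ref{geometry}, we bound $h(K)$ in terms of volume and deduce Theorem \ref{main}.
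That step is an adaptation of an argument of Detcherry and Kalfagianni \cite{dk},
and we include it only as a tool. Section \ref{change-section} proves Theorem
\ref{changes}.

\begin{notation}
From now on, $C$ is a positive universal constant whose value may change from
line to line. The constants implied by $O(\cdot)$ are also universal, except in
Section \ref{change-section}, where we work with formal power series.
\end{notation}

\section{States and Face Graphs}\label{states}

In this section, we set up the state sum and simplify the diagram on which it
is computed.

\subsection{The state sum}\label{sum-section}

Let $D$ be any diagram of a link $K$. Let $E$ be its set of crossings, and put
$c = c(D)$ and $d = d(D)$. Each crossing has an $A$-smoothing and a
$B$-smoothing. The two arcs of the $A$-smoothing turn around two opposite corners
of the crossing. We call these the \emph{$A$-corners}, and the other two the
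\emph{$B$-corners}.

Let $s_A$ and $s_B$ be the numbers of circles in the all-$A$ and all-$B$ states.
The genus of the Turaev surface of $D$ is
$$g = \tfrac12 (c + 2 - s_A - s_B).$$

Given $S \subset E$, start with the all-$A$ state and switch the smoothings at the
crossings of $S$, one at a time. Each switch merges two circles or splits one.
Let $\mu(S)$ be the number of merges. The final state has
$s_A + \abs{S} - 2\mu(S)$ circles, so $\mu(S)$ does not depend on the order of the
switches. In particular, $\mu$ is monotone under inclusion.

We normalize the Kauffman bracket $\langle D \rangle$ so that every circle has
value $-A^2 - A^{-2}$. Put
$$x = A^{-4}, \qquad v = -(1+x), \qquad z = \frac{x}{(1+x)^2} \, .$$
Dividing the state sum by $A^c(-A^2)^{s_A}$ gives
\begin{equation}\label{FA}
F_A(x) := \frac{\langle D \rangle}{A^c(-A^2)^{s_A}}
= (1+x)^{s_A} \sum_{S \subset E} v^{\abs{S}} z^{\mu(S)} .
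\end{equation}
This is a polynomial in $x$. Let $F_B$ be the same polynomial for the mirror image
of $D$. The Jones polynomial is nonzero, since $\abs{V_K(1)}$ is a power of $2$.
Hence
$$P(x) := x^{\spn V_K} \, V_K(x) V_K(1/x)$$
is a polynomial with integer coefficients, and $P(0) \neq 0$. When we multiply the
brackets of $D$ and its mirror image, the writhe corrections cancel, leaving
\begin{equation}\label{product}
F_A(x) F_B(x) = \pm\, x^{d-g} (1+x)^2 P(x).
\end{equation}
Thus $d-g$ is the order of vanishing of $F_AF_B$ at $0$. This recovers Turaev's
inequality $g \leq d$ \cite{turaev}.

\begin{define}
Color the faces of $D$ black and white in checkerboard fashion, and let $\Gamma$
and $\Gamma^*$ be the Tait graphs on the black and white faces. The \emph{face
graph} is the planar graph $\Phi = \Gamma \sqcup \Gamma^*$. Each crossing $e$ gives
two edges of $\Phi$: an \emph{$A$-edge} $e_A$ joining the faces at its $A$-corners,
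and a \emph{$B$-edge} $e_B$ joining the faces at its $B$-corners.
\end{define}

The \emph{rank} of a set of edges in a graph is the size of a maximal forest in
that set. Write $\rho$ and $\rho^*$ for the rank functions of $\Gamma$ and
$\Gamma^*$, viewed as functions on subsets of $E$. By planar duality,
$$\rho^*(S) = \abs{S} + \rho(E \setminus S) - \rho(E).$$
Let $E_A$ be the set of crossings whose $A$-corners are black, and let
$E_B = E \setminus E_A$. Then the rank of $\{e_A : e \in S\}$ in $\Phi$ is
$$\rk(S) = \rho(S \cap E_A) + \rho^*(S \cap E_B).$$

\begin{lemma}\label{rank-lemma}
For every $S \subset E$,
\begin{enumerate}
\item $g = \rho(E_A) + \rho(E_B) - \rho(E)$,
\item $\mu(S) = \rho(E_B \triangle S) - \rho(E_B) + \abs{S \cap E_B}$, and
\item $\mu(S) \geq \rk(S) - g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a state, let $X$ be the set of crossings at which it joins the two black
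corners. Its circles bound a neighborhood of the spanning subgraph of $\Gamma$ with
edge set $X$. By Euler's formula, there are
$\rho(E) + 1 - 2\rho(X) + \abs{X}$ of them. We have $X = E_B$ for the all-$A$ state,
$X = E_A$ for the all-$B$ state, and $X = E_B \triangle S$ after switching $S$. This
gives (1) and (2).

For (3), put $S_1 = S \cap E_A$, $S_2 = S \cap E_B$, and $X = E_B \triangle S$. Rank is
submodular, so
$$\rho(X) + \rho(E_A) \geq \rho(X \cup E_A) + \rho(X \cap E_A)
= \rho(E \setminus S_2) + \rho(S_1).$$
Substituting in (2) and using (1) gives
$\mu(S) \geq \rho(S_1) + \rho^*(S_2) - g$.
\end{proof}

\subsection{Collapsing the twist regions}

Until the end of Section \ref{cluster}, $D$ is a reduced diagram of a link with $k$
components, and $t = t(D) \geq 3$. Each twist region is then an alternating row of
crossings, with two sides and two ends.

Replace each twist region by one crossing of the same handedness. The result is a
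prime diagram $\hD$ with $t$ crossings. From now on, $E$, $\mu$, $\Gamma$, and $\Phi$
refer to $\hD$, and $\hat s_A$, $\hat s_B$ count the circles in its all-$A$ and all-$B$
states. Since $\hD$ is prime, $\Gamma$ and $\Gamma^*$ have no loops or cut vertices.
Collapsing a region of $m$ crossings lowers both $c$ and $s_A + s_B$ by $m-1$, so
\begin{equation}\label{hat-genus}
\hat s_A + \hat s_B = t + 2 - 2g .
\end{equation}

\begin{define}
Suppose that $e \in E$ stands for a twist region with $m_e$ crossings. The edge of
$\Phi$ that joins the faces at the two ends of the region has \emph{length} $m_e$. The
edge that joins the faces at its two sides has \emph{length} $1$.
\end{define}

\begin{lemma}\label{collapse}
We have
\begin{equation}\label{collapsed-sum}
F_A(x) = (1+x)^{\hat s_A} \Bigl( \prod_{e \in E} a_e \Bigr) Z, \qquad
Z = \sum_{S \subset E} w(S) \, z^{\mu(S)}, \qquad w(S) = \prod_{e \in S} w_e ,
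\end{equation}
where, with $m = m_e$,
\begin{align*}
a_e &= 1, & w_e &= (-x)^m - 1 && \text{if $e_A$ has length $1$,} \\
a_e &= \frac{1 - (-x)^m}{1+x}, & w_e &= - \frac{(1+x)^2(-x)^{m-1}}{1 - (-x)^m}
&& \text{if $e_A$ has length $m \geq 2$.}
\end{align*}
\end{lemma}

\begin{proof}
We carry out the sum \eqref{FA} over one twist region at a time. Suppose that $e_A$
has length $1$. Switching a non-empty set of crossings in the region acts like
switching $e$, followed by splits that create bigon circles. These sets have total
weight $(1+v)^m - 1 = (-x)^m - 1$.

Suppose that $e_A$ has length $m \geq 2$. The all-$A$ state has $m-1$ extra circles in
the region, giving a factor $(1+x)^{m-1}$. If we switch a proper subset of the region,
then every switch is a merge, and the rest of the diagram sees $e$ unswitched. So
$$a_e = (1+x)^{m-1}\bigl((1+vz)^m - (vz)^m\bigr).$$
Switching the whole region amounts to $m-1$ merges followed by a switch of $e$. So
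$a_ew_e = (1+x)^{m-1}v^m z^{m-1}$. Now substitute $vz = -x/(1+x)$.
\end{proof}

For $0 < x \leq 1/2$, it follows that
\begin{equation}\label{weights}
\abs{w_e + 1} \leq x \ \text{ in length $1$}, \qquad
\abs{w_e} \leq 3x^{m-1} \ \text{ in length $m \geq 2$.}
\end{equation}

\begin{lemma}\label{sparse}
The edges of $\Phi$ of length $1$ form a simple graph. The edges of length $2$ form a
graph whose first Betti number is less than $2k$.
\end{lemma}

\begin{proof}
The first statement holds because $D$ is twist-reduced. For the second, consider the
subgraph of $\Gamma$ formed by its edges of length $2$, each drawn along the axis of its
twist region. Let $b$ be its first Betti number. In the projection of $D$, replace each
of these twist regions by two strands parallel to the axis. We still have $k$ closed
curves, and they are now disjoint from the subgraph. Each of the $b+1$ complementary
regions of the subgraph contains one of these curves, so $b < k$. The same argument
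applies to $\Gamma^*$.
\end{proof}

\subsection{Mixed faces}

Call a face of $\hD$ \emph{mixed} if it has both an $A$-corner and a $B$-corner. These
are the faces at which $\hD$ fails to alternate. There can be arbitrarily many of them
even when $g=1$, but only because of long chains of $2$-string tangles, as in the work
of Armond and Lowrance \cite{arm-low}. We remove such chains by reordering the tangles.

\begin{lemma}\label{mixed}
Without changing the partition $E = E_A \sqcup E_B$ or the rank function $\rho$, we may
replace $\hD$ by a prime diagram with at most $18g$ mixed faces.
\end{lemma}

\begin{proof}
If $E_A$ or $E_B$ is empty, no face is mixed. Otherwise, call the connected components of
the edge sets $E_A$ and $E_B$ in $\Gamma$ the \emph{pieces}. Form a graph $\mathcal B$ with
one node for each piece and one edge for each mixed vertex of $\Gamma$, joining the two
pieces that contain that vertex. Then $\mathcal B$ is connected and bipartite. By Lemma
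\ref{rank-lemma}(1), its first Betti number is $g$. Every node has valence at least $2$,
since $\Gamma$ has no cut vertex.

Suppose that $\mathcal B$ contains a path through three distinct nodes $G_1, G_2, G_3$ of
valence $2$. Let $G_0$ be the union of the other edges of $\Gamma$. Then $\Gamma$ is a
necklace of four connected subgraphs $G_0, G_1, G_2, G_3$, in which consecutive subgraphs
share one vertex and the others are disjoint. As $\Gamma$ has no cut vertex, two of its
faces border all four subgraphs, and each remaining face borders only one.

Restring the necklace in the order $G_0, G_1, G_3, G_2$. The new plane graph has the same
cycles, regarded as sets of edges. So it has the same rank function, and has no loops or cut
vertices. The number of mixed white faces is unchanged. The number of mixed black faces
drops by two, because neither the junction of $G_1$ with $G_3$ nor that of $G_2$ with $G_0$
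is mixed. There is a dual move in $\Gamma^*$, which preserves $\rho^*$ and hence $\rho$.
Apply these moves until none is available.

Now either $\mathcal B$ is a cycle of length $2$ and $g=1$, or $\mathcal B$ is obtained from a
graph with at most $3g-3$ edges by dividing each edge into at most three parts. So there are
at most $9g$ mixed black faces, and likewise at most $9g$ mixed white ones.
\end{proof}

By Lemma \ref{rank-lemma} and its proof, this replacement does not affect $\mu$, $g$,
$\hat s_A$, or $\hat s_B$. Hence it does not affect \eqref{collapsed-sum} or its counterpart
for $F_B$. The conclusions of Lemma \ref{sparse} also persist, as they depend only on $\rho$
and $\rho^*$. We therefore assume that $\hD$ has at most $18g$ mixed faces.

\section{A Cluster Expansion for the Bracket}\label{cluster}

The goal of this section is the following estimate.

\begin{theorem}\label{decay}
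There is a universal constant $x_0 \in (0, 1/2]$ such that for every reduced diagram with
$t \geq 3$ twist regions and every $x \in (0, x_0]$,
$$\abs{F_A(x) F_B(x)} \;\leq\; C^{g+k} \, x^{-2g} \, e^{-xt/4} .$$
\end{theorem}

Throughout the section, $x>0$ is smaller than a suitable universal constant.

\subsection{Heavy and light faces}

Fix $L = 24000$. Begin with the set of faces of $\hD$ that are mixed or have more than $L$
corners. There are $4t$ corners in all, so this set has size $H_0 \leq 18g + 4t/L$. As long
as some face outside the set is joined to it by four or more edges of $\Phi$ of length $1$,
add that face to the set. Call the faces in the final set \emph{heavy}, and all other faces
\emph{light}.

The edges of length $1$ form a simple planar graph. So if $j$ faces were added, then
$4j \leq 3(H_0 + j)$. Thus the number $H$ of heavy faces satisfies
\begin{equation}\label{heavy-count}
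H \leq 4H_0 \leq 72 g + 16t/L .
\end{equation}

A \emph{leg} is an edge of $\Phi$ with one light and one heavy endpoint. Every light face has
at most three legs of length $1$. Let $\nu_j$ be the number of light faces with exactly $j$
legs of length $1$.

\begin{lemma}\label{legs}
We have $\nu_3 \leq 2H$ and $\nu_2 \leq t/2 + 3H$.
\end{lemma}

\begin{proof}
The legs of length $1$ at the faces counted by $\nu_3$ form a simple, bipartite, planar graph.
Hence $3\nu_3 \leq 2(\nu_3 + H)$.

Next, suppose that $e_A$ and $e_B$ are both legs. Then $e$ has heavy faces at two adjacent
corners, so it is an endpoint of an edge of $\hD$ with a heavy face on each side. Because $\hD$
is prime, two faces share at most one edge. By planarity, there are at most $3H$ such edges,
and so at most $6H$ such crossings. Therefore $\Phi$ has at most $t + 6H$ legs, which gives
$2\nu_2 \leq t + 6H$.
\end{proof}

The coefficient $1/2$ in this lemma is essential. Up to errors, each twist region will save a
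factor $e^{-x}$ in $F_AF_B$, and each face counted by $\nu_2$ may take one such factor back.

\subsection{Clusters}

We now concentrate on $F_A$, and identify each crossing $e$ with the edge $e_A$. A light face
is not mixed. Let $\Lambda$ be the set of light faces whose corners are all $A$-corners. The
other light faces meet no $A$-edge and play no part in $F_A$. Each face in $\Lambda$ has its own
circle in the all-$A$ state, running just inside its boundary.

\begin{define}
A \emph{cluster} is a non-empty set $\gamma$ of $A$-edges, each with a light endpoint, that is
connected through light vertices. Its \emph{support} $\supp \gamma \subset \Lambda$ is the set of
light vertices that it meets, and its \emph{size} $\|\gamma\|$ is the number of these vertices. A
cluster is \emph{local} if it contains at most one leg. For a local cluster with $j \in \{0,1\}$
legs, put
$$\zeta(\gamma) = w(\gamma) \, z^{\|\gamma\| - 1 + j}.$$
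\end{define}

Light vertices have valence at most $L$. So at most $C^n$ clusters of size $n$ contain a given
vertex of $\Lambda$, and each of them has $\abs{w(\gamma)} \leq C^n$.

Every $S \subset E$ splits uniquely into a set $S_0$ of edges with two heavy endpoints and a
family of clusters with disjoint supports.

\begin{lemma}\label{factor}
Let $\mathcal N$ be the family of non-local clusters of $S$, and let $S'$ be the union of $S_0$
with these clusters. Then
$$w(S) z^{\mu(S)} = w(S') z^{\mu(S')} \prod_{\gamma \text{ local}} \zeta(\gamma),
\qquad \mu(S') \geq \mu(S_0) + \sum_{\gamma \in \mathcal N} \|\gamma\| .$$
\end{lemma}

\begin{proof}
Let $\gamma$ be a local cluster of $S$. Switch $S \setminus \gamma$ first. This leaves the circles
of $\supp \gamma$ untouched. Next switch a spanning tree of $\supp\gamma$ in $\gamma$, which gives
$\|\gamma\| - 1$ merges. Each further edge of $\gamma$ with two light endpoints adds a band to a
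connected subsurface of $S^2$, and so gives a split. Finally, the leg, if there is one, joins a
boundary circle of this subsurface to a circle outside it, and gives a merge. This proves the
first formula.

For the second, switch $S_0$ first. Then attach the faces in the supports of the non-local
clusters to the heavy faces, one at a time, along a forest. Each of these switches involves a
previously untouched circle and a different circle, so it is a merge.
\end{proof}

For $U \subset \Lambda$, define
$$\Xi(U) = \sum \prod_\gamma \zeta(\gamma),$$
where the sum runs over all families of local clusters with disjoint supports in $U$, including
the empty family. Let $p(U)$ be the number of $A$-edges of length $1$ that have one endpoint in $U$
and whose other endpoint is heavy or in $U$. The next lemma is the only place where the signs in
the state sum are used. Its proof is the standard induction on ratios; compare \cite{sokal}.

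\begin{lemma}\label{gas}
For all $U \subset \Lambda$, we have
$0 < \Xi(U) \leq \exp\bigl(-x\,p(U) + Cx^2 \abs{U}\bigr)$.
\end{lemma}

\begin{proof}
We show by induction on $\abs{U}$ that $\Xi(U) > 0$ and that, for $u \in U$,
\begin{equation}\label{ratio}
\frac{\Xi(U)}{\Xi(U \setminus u)} = 1 - x \bigl( p(U) - p(U \setminus u) \bigr) + O(x^2).
\end{equation}
All that we assume about smaller sets is that their ratios lie within $(L+1)x \leq 1/2$ of $1$.
Once $x$ is small, \eqref{ratio} restores this assumption for $U$, because
$0 \leq p(U) - p(U \setminus u) \leq L$. So the implied constant does not grow during the induction.

Sorting the families by the cluster that contains $u$, we get
$$\frac{\Xi(U)}{\Xi(U \setminus u)} = 1 + \sum_{u \in \supp\gamma \subset U} \zeta(\gamma) \,
\frac{\Xi(U \setminus \supp \gamma)}{\Xi(U \setminus u)} \, ,$$
where $\gamma$ is local. The last fraction is at most $2^{\|\gamma\|}$. Hence the terms in which $z$
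has exponent at least $2$ contribute at most $\sum_{n \geq 1} C^n x^{\max(2,\, n-1)} = O(x^2)$ in
absolute value. Since $\Phi$ has no loops, all other terms have exponent $1$. They are of two kinds.

First, $\gamma$ may be a single leg at $u$. By \eqref{weights}, it contributes $-x + O(x^2)$ if it has
length $1$, and $O(x^2)$ otherwise.

Second, $\gamma$ may be a non-empty set of edges between $u$ and one neighbor $u' \in U$. For fixed
$u'$, these clusters contribute
$$z \, \Bigl( \prod_{e} (1 + w_e) - 1 \Bigr) \bigl(1 + O(x)\bigr),$$
where $e$ runs over the edges between $u$ and $u'$. This is $-x + O(x^2)$ if one of these edges has
length $1$, and $O(x^2)$ otherwise. By Lemma \ref{sparse}, at most one of them has length $1$.

Adding these terms proves \eqref{ratio}. The lemma follows by removing the vertices of $U$ one at a
time.
\end{proof}

\subsection{The remaining terms}

We estimate the rest of the state sum by absolute values. Let $\nu_j^A$ be the number of faces in
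$\Lambda$ with exactly $j$ legs of length $1$. Note that $\abs{\Lambda} \leq t+2$.

\begin{lemma}\label{nonlocal}
Summing over all families $\mathcal N$ of non-local clusters with disjoint supports,
$$\sum_{\mathcal N} \prod_{\gamma \in \mathcal N} \abs{w(\gamma)} (z e^{Lx})^{\|\gamma\|}
\leq \exp\bigl( x(\nu_2^A + 4\nu_3^A) + Cx^2t \bigr).$$
\end{lemma}

\begin{proof}
The left side is at most the exponential of
$\sum_\gamma \abs{w(\gamma)} (ze^{Lx})^{\|\gamma\|}$, summed over all non-local clusters. Those of size
at least $2$ contribute $O(x^2t)$. By \eqref{weights}, so do those of size $1$ that contain an edge of
length at least $2$. Any other non-local cluster is a set of two or more legs of length $1$ at a single
face, and contributes $x + O(x^2)$. A face with two such legs carries one of these clusters, and a face
with three carries four.
\end{proof}

\begin{lemma}\label{heavy-sum}
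Summing over all sets $S_0$ of $A$-edges with two heavy endpoints,
$$\sum_{S_0} \abs{w(S_0)} z^{\mu(S_0)} \leq (4/x)^g \exp \bigl( x(84H + 6k) + 3x^2t \bigr).$$
\end{lemma}

\begin{proof}
Let $S_1$ be the set of edges of length $1$ in $S_0$. Since $x/4 \leq z \leq x$, Lemma
\ref{rank-lemma}(3) gives $z^{\mu(S_0)} \leq (4/x)^g x^{\rk(S_1)}$. So we may sum separately over the
edges of length $1$ and the longer ones.

By Lemma \ref{sparse}, the heavy faces span at most $H + 2k$ edges of length $2$. By \eqref{weights},
the longer edges therefore give a factor
$$\prod_e (1 + \abs{w_e}) \leq \exp\bigl(3x(H+2k) + 3x^2t\bigr).$$

The edges of length $1$ between heavy faces form a simple planar graph, with at most $3H$ edges. Assign
to each $S_1$ a maximal forest $T \subset S_1$, so that $\rk(S_1) = \abs{T}$. Each edge of $S_1$ has both
endpoints in one tree of $T$, and by planarity at most $3\abs{T}$ edges have this property. As
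$\abs{w_e} \leq 2$, the sets assigned to $T$ contribute at most $3^{3\abs{T}} x^{\abs{T}}$. The sum over all
$T$ is at most $(1 + 27x)^{3H} \leq e^{81xH}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
In the sum $Z$ of \eqref{collapsed-sum}, fix $S_0$ and the family $\mathcal N$ of non-local clusters. By
Lemma \ref{factor}, summing over the local clusters gives the factor $\Xi(U)$, where $U$ is the complement
in $\Lambda$ of the supports of $\mathcal N$. Moreover,
$$p(U) \geq p(\Lambda) - L \sum_{\gamma \in \mathcal N} \|\gamma\|.$$
Thus Lemmas \ref{factor}--\ref{heavy-sum} yield
$$\abs{Z} \leq (4/x)^g
\exp \Bigl( x \bigl( -p(\Lambda) + \nu_2^A + 4\nu_3^A + 84H + 6k \bigr) + Cx^2t \Bigr).$$

Let $\ell$ be the number of $A$-edges of length at least $2$. The factor in front of $Z$ in
\eqref{collapsed-sum} is at most $\exp(x(\hat s_A - \ell) + Cx^2t)$. At most $3H$ edges of length $1$ have two
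heavy endpoints, so $p(\Lambda) \geq t - \ell - 3H$. Therefore
$$\abs{F_A(x)} \leq (4/x)^g
\exp \Bigl( x \bigl( \hat s_A - t + \nu_2^A + 4\nu_3^A + 87H + 6k \bigr) + Cx^2t \Bigr).$$

The same estimate holds for $F_B$, with the same heavy faces, and $\nu_j^A + \nu_j^B = \nu_j$. Multiply the
two estimates and apply \eqref{hat-genus} and Lemma \ref{legs}. This gives
$$\abs{F_A(x)F_B(x)} \leq (4/x)^{2g}
\exp \Bigl( x \bigl( -t/2 + 2 + 185H + 12k \bigr) + Cx^2t \Bigr).$$
By \eqref{heavy-count} and the choice of $L$, we have $185H \leq t/8 + Cg$. Finally, choose $x_0$ so small
that the term $Cx^2t$ is at most $xt/8$.
\end{proof}

\section{From the Real Axis to the Unit Circle}\label{circle}

We now convert the smallness in Theorem \ref{decay} into a lower bound on $h(K)$. We first record the easy
upper bound. Estimates of this kind are due to Champanerkar and Kofman \cite{ck} and to Silver, Stoimenow,
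and Williams \cite{ssw}.

\begin{lemma}\label{easy}
Every diagram $D'$ of $K$ satisfies $h(K) \leq C\, t(D')$.
\end{lemma}

\begin{proof}
Let $\abs{A} = 1$, and suppose that $\delta = -A^2 - A^{-2} \neq 0$. In the bracket, a twist region with $m$
net half-twists equals $A^m$ times one crossingless tangle plus $((-A^{-3})^m - A^m)/\delta$ times the other.
After expanding every twist region, each term has between $1$ and $t(D') + 1$ circles. Since
$\abs{\delta} = \abs{1+x} \leq 2$, we obtain
$$\abs{V_K(x)} \leq \bigl( 2 + 4/\abs{1+x} \bigr)^{t(D')}.$$
The function $\log(2 + 4/\abs{1+x})$ is positive and integrable on the unit circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist-height}]
The first inequality is Lemma \ref{easy}. For the second, we may assume that $t = t(D) \geq 3$, because
$k \geq 1$. Let $I = [x_0/2, x_0]$. By \eqref{product}, Theorem \ref{decay}, and the inequality
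$0 \leq g \leq d$,
$$\log \abs{P(x)} \;\leq\; M := C(d+k) - x_0t/8 \qquad \text{for } x \in I.$$

Let $\Omega$ be the open unit disk with $I$ removed. Let $\omega$ be the harmonic function on $\Omega$ with
boundary values $1$ on $I$ and $0$ on the unit circle. Then $\omega(0)$ is a positive universal constant. Let
$u \geq 0$ be the harmonic function on the whole disk with boundary values $\log^+\abs{P}$. On the unit circle
$\abs{P} = \abs{V_K}^2$, so $u(0) = 2h(K)$.

The subharmonic function $\log\abs{P}$ is at most $u + M\omega$ on $\partial\Omega$, and hence on $\Omega$. Since
$P(0)$ is a nonzero integer,
$$0 \leq \log\abs{P(0)} \leq 2h(K) + \omega(0) \bigl( C(d+k) - x_0t/8 \bigr).$$
Solving for $t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
For (1), each component of the link passes through a twist region of $D'$, so $k \leq 2t(D')$. Now apply
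Theorem \ref{twist-height} to $D$ and Lemma \ref{easy} to $D'$. For (2), apply Theorem \ref{twist-height} and
\eqref{upper} to a reduced diagram with $c(K)$ crossings.
\end{proof}

\section{Roots of Unity and Volume}\label{geometry}

Detcherry and Kalfagianni \cite{dk} bounded the Turaev--Viro invariants at one particular root of unity by
triangulating the thick part of a hyperbolic manifold. We use the same triangulation at all roots of unity of a
given prime order, and then average.

\subsection{Triangulations and state sums}

\begin{define}
For a link $K \subset S^3$, let $\tau(K)$ be the least number of tetrahedra in a triangulation of the exterior of a
link that contains $K$ as a sublink.
\end{define}

Each boundary torus contains a triangle, so $K$ has at most $4\tau(K)$ components. We will need two published
results.

\begin{theorem}[J{\o}rgensen--Thurston \cite{thur-notes, kob-rieck}]\label{jt}
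Every orientable hyperbolic $3$-manifold $M$ of finite volume contains a link of closed geodesics, possibly empty,
such that removing neighborhoods of this link and of the cusps leaves a manifold that can be triangulated with at most
$C \vol(M)$ tetrahedra. In particular, $\tau(K) \leq C \vol(S^3 \setminus K)$ for every hyperbolic link $K$.
\end{theorem}

Let $r \geq 3$, let $A$ be a primitive $4r$-th root of unity, and put $q = A^2$ and $\xi = A^4$. Write
$$\{n\} = q^n - q^{-n}, \qquad [n] = \{n\}/\{1\}, \qquad \{n\}! = \{1\}\cdots\{n\}, \qquad
\eta^2 = \abs{\{1\}}^2/2r .$$

\begin{theorem}[Detcherry--Kalfagianni--Yang {\cite[Theorem 1.1]{dky}}]\label{dky}
For every link $K' \subset S^3$,
$$TV_r(S^3 \setminus K', q) = \eta^2 \sum_{\mathbf i} \abs{J_{K', \mathbf i}(\xi)}^2 .$$
Here $\mathbf i$ runs over the colorings of the components of $K'$ by $1, \ldots, r-1$, and the colored Jones polynomial
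$J$ is normalized to take the value $[i]$ on the unknot with color $i$.
\end{theorem}

We recall the shape of the state sum that defines $TV_r$; see \cite{ben-pet, dk, dky}. Triangulate the exterior of $K'$,
and cone each boundary torus to an ideal vertex. The sum runs over the admissible colorings of the edges by
$0, \ldots, r-2$. Each term has a factor $\eta^2 \leq 1$ for each non-ideal vertex, a factor $\pm[i+1]$ for each edge of
color $i$, and a $6j$-symbol for each tetrahedron. In absolute value, the $6j$-symbol is
\begin{equation}\label{sixj}
\abs{\{1\}} \prod_{a=1}^4
\abs{ \frac{\prod_{b=1}^3 \{Q_b - T_a\}!}{\{T_a + 1\}!} }^{1/2}
\abs{ \sum_j \frac{(-1)^j \{j+1\}!}{\prod_{a=1}^4 \{j - T_a\}! \, \prod_{b=1}^3 \{Q_b - j\}!} } .
\end{equation}
Here the $T_a$ are the half-sums of the colors around the four faces, and the $Q_b$ are the half-sums around the three
quadrilaterals. The nonzero terms have $\max T_a \leq j \leq \min Q_b$ and $j \leq r-2$. By admissibility, all of the
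factorials that then appear have arguments between $0$ and $r-1$.

Note that $\abs{\{n\}!} = \prod_{j=1}^n \abs{1 - \xi^j}$. Accordingly, for a primitive $r$-th root of unity $\xi$, define
$$\beta(\xi) = \max_{0 \leq n < r} \Bigl\vert \sum_{j=1}^n \log\abs{1 - \xi^j} \Bigr\vert .$$

\begin{lemma}\label{root-bound}
Let $r$ be an odd prime, and let $\xi$ be a primitive $r$-th root of unity. Then
$$\log^+\abs{V_K(\xi)} \leq C\, \tau(K) \bigl( \log r + \beta(\xi) \bigr).$$
\end{lemma}

\begin{proof}
Write $\xi = e^{2\pi i l/r}$ with $l$ odd. Then $A = e^{\pi i l/2r}$ is a primitive $4r$-th root of unity with
$A^4 = \xi$. Let $K' \supset K$ realize $\tau(K)$. After coning, we have $n \leq 5\tau(K)$ tetrahedra and at most $6n$
edges. Each edge has fewer than $r$ colors, each with weight at most $r$ in absolute value. By \eqref{sixj}, each
$6j$-symbol has absolute value at most $2r e^{16\beta(\xi)}$. Hence
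$$TV_r(S^3 \setminus K', q) \leq \bigl( 2r^{13} e^{16\beta(\xi)} \bigr)^n .$$

All the terms in Theorem \ref{dky} are non-negative. Keep only the one in which $K$ has color $2$ and $K' \setminus K$ has
the trivial color $1$. This gives
$$TV_r(S^3 \setminus K', q) \geq \eta^2 \abs{[2]}^2 \abs{V_K(\xi)}^2
= \frac{\abs{1 - \xi^2}^2}{2r} \abs{V_K(\xi)}^2 \geq \frac{8}{r^3} \abs{V_K(\xi)}^2 .$$
Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Averaging}

For some roots $\xi$, the quantity $\beta(\xi)$ is of order $r$. On average, it is far smaller. The following is a standard
type of estimate for products of sines.

\begin{lemma}\label{average}
For an odd prime $r$, the mean of $\beta(\xi)$ over the primitive $r$-th roots of unity is at most $C \log^2 r$.
\end{lemma}

\begin{proof}
For $0 < j < r$, we have $\log\abs{1 - \xi^j} = - \mathrm{Re} \sum_{m \geq 1} \xi^{jm}/m$. By partial summation, the terms
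with $m > r^2$ contribute at most $2/(r^2\abs{1 - \xi^j}) \leq 1/r$ in absolute value. Summing the remaining terms over
$j \leq n$ as geometric series, we find that
$$\beta(\xi) \leq 1 + \sum_{\substack{m \leq r^2 \\ r \mid m}} \frac{r}{m}
+ \sum_{\substack{m \leq r^2 \\ r \nmid m}} \frac{2}{m \abs{1 - \xi^m}} \, .$$
The first sum is $O(\log r)$. If $r \nmid m$, then $\xi^m$ runs over all the primitive roots as $\xi$ does. Since
$\abs{1 - e^{2\pi i l/r}} \geq 4l/r$ for $0 < l < r/2$, the mean of $1/\abs{1 - \xi^m}$ is $O(\log r)$. So the mean of the
second sum is $O(\log^2 r)$.
\end{proof}

\begin{prop}\label{height-tau}
If $K$ has a diagram with $c \geq 2$ crossings, then $h(K) \leq C\, \tau(K) \log^2 c$.
\end{prop}

\begin{proof}
Let $f(\theta) = \log^+\abs{V_K(e^{i\theta})}$. The bracket has $2^c$ states, each with at most $c+1$ circles, so
$0 \leq f \leq c \log 4$. The function $\abs{V_K(e^{i\theta})}^2$ is a trigonometric polynomial of degree at most $c$. Thus
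the circle divides into at most $2c$ arcs on which $f$ is monotone, and the total variation of $f$ is $O(c^2)$.

Choose a prime $r$ with $c^2 < r \leq 2c^2$. The mean of $f$ over the circle differs from its mean over the $r$-th roots of
unity by at most the total variation divided by $r$, which is $O(1)$. The root $1$ contributes $O(1)$ to the latter mean. By
Lemmas \ref{root-bound} and \ref{average}, the other roots contribute at most $C\tau(K)\log^2 r$.
\end{proof}

We can now prove the main theorem, which we restate in an equivalent form.

\medskip

\noindent\textbf{Theorem \ref{main}.} \emph{Every reduced diagram $D$ of a hyperbolic link $K$ satisfies}
$$t(D) \leq C \bigl( d(D) + \vol(S^3 \setminus K) \log^2 c(D) \bigr).$$

\begin{proof}
Since $k \leq 4\tau(K)$, Theorem \ref{twist-height} and Proposition \ref{height-tau} give
\begin{equation}\label{tau-form}
t(D) \leq C \bigl( d(D) + \tau(K) \log^2 c(D) \bigr).
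\end{equation}
By Theorem \ref{jt}, $\tau(K) \leq C \vol(S^3 \setminus K)$.
\end{proof}

Hyperbolicity enters only in the last line. Inequality \eqref{tau-form} holds for every reduced diagram with at least two
crossings.

\section{Changing Crossings in an Alternating Diagram}\label{change-section}

By \eqref{product}, computing the defect amounts to finding $g$ and the orders of vanishing of $F_A$ and $F_B$. We do this for
the diagrams of Theorem \ref{changes}. In this section, the notation of \S\ref{sum-section} refers to $D$ itself, with no
collapsing. The symbol $O(x^j)$ denotes a formal power series divisible by $x^j$.

\begin{proof}[Proof of Theorem \ref{changes}]
Color the faces so that the $A$-corners of $D_0$ are black. Then for the diagram $D$ we have $E_B = N$. By hypothesis (1), $N$
is a matching in both $\Gamma$ and $\Gamma^*$. Hence $\rho(N) = n$ and $\rho(E \setminus N) = \rho(E)$, and Lemma
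\ref{rank-lemma}(1) gives $g = n$. For $e \in N$, let $b(e)$ be the number of common neighbors of its endpoints in $\Gamma$. We
claim that
\begin{equation}\label{leading}
F_A(x) = x^n \prod_{e \in N} \bigl( b(e) - 1 \bigr) + O(x^{n+1}).
\end{equation}
The same formula then holds for $F_B$, with $\Gamma^*$ in place of $\Gamma$. By hypothesis (2), $F_AF_B$ vanishes to order exactly
$2n$. So $d(D) = g + 2n = 3n$, and the volume bound follows from Theorem \ref{main}.

It remains to prove \eqref{leading}. For $T \subset N$, let $\rho_T$ be the rank function of the contraction $\Gamma/T$, and put
$$Z_T = \sum_{S \subset E \setminus N} v^{\abs{S}} z^{\rho_T(S)} .$$
Sort the terms of \eqref{FA} according to the set $T \subset N$ of crossings that are not switched. By Lemma \ref{rank-lemma}(2),
\begin{equation}\label{alternating-sum}
F_A(x) = (1+x)^{s_A + n} \sum_{T \subset N} (-1)^{n - \abs{T}} (1+x)^{-\abs{T}} Z_T .
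\end{equation}
Since $D_0$ is twist-reduced, no edge is parallel to an edge of $N$. So $\Gamma/T$ has no loops, and
$Z_T = 1 - p_T x + O(x^2)$, where $p_T$ is the number of parallel classes of $E \setminus N$ in $\Gamma/T$.

By M\"obius inversion, there are unique power series $\lambda_J$ such that
$$\log \bigl( (1+x)^{-\abs{T}} Z_T \bigr) = \sum_{J \subset T} \lambda_J \qquad \text{for all } T \subset N.$$
Contracting $e$ merges $b(e)$ pairs of parallel classes, so $\lambda_{\{e\}} = (b(e) - 1)x + O(x^2)$. We now show that
\begin{equation}\label{cumulant}
\lambda_J = O(x^{\abs{J}+1}) \qquad \text{when } \abs{J} \geq 2 .
\end{equation}

For such $J$, we have $\lambda_J = \sum_{T \subset J} (-1)^{\abs{J \setminus T}} \log Z_T$. Expand $\log Z_T$ as a series in the
terms of $Z_T$ with $S \neq \emptyset$. Let $\phi_T(Y)$ collect the products whose sets $S$ have union $Y$. Rank is subadditive,
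so $\phi_T(Y) = O(x^{\rho_T(Y)})$. If $Y$ is disconnected in $\Gamma/T$, then the sum over subsets of $Y$ factors and its logarithm
is additive, so $\phi_T(Y) = 0$. If $Y$ misses both endpoints of some $e \in J$, then $\phi_T(Y)$ does not depend on whether
$e \in T$, and these terms cancel in $\lambda_J$.

Thus a set $Y$ contributes to $\lambda_J$ only if it is connected in $\Gamma/J$ and meets all $\abs{J}$ contracted vertices. Each
contracted vertex then has a neighbor in $Y$. By hypothesis (1), these neighbors are distinct and uncontracted. Therefore
$$\rho_T(Y) \geq \rho_J(Y) \geq 2\abs{J} - 1 \geq \abs{J} + 1$$
for all $T \subset J$, which proves \eqref{cumulant}.

Finally, write
$$(1+x)^{-\abs{T}} Z_T = Z_\emptyset \prod_{\emptyset \neq J \subset T} \bigl( 1 + (e^{\lambda_J} - 1) \bigr).$$
By inclusion--exclusion, the sum in \eqref{alternating-sum} equals $Z_\emptyset$ times the sum of $\prod_J (e^{\lambda_J} - 1)$ over
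all families of non-empty sets $J$ that cover $N$. The family of all singletons gives the leading term in \eqref{leading}. Every
other family contains a set with $\abs{J} \geq 2$, and so contributes $O(x^{n+1})$ by \eqref{cumulant}.
\end{proof}

\end{document}
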